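\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\cov}{covol}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\begin{document}
\title{Dense module lattices over every division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cO$ be an order in a division algebra of dimension $m$ over $\Q$, and let $G_0$ be a finite group of units of $\cO$. Gargava showed that some $\cO$-lattice of rank two has packing density at least $2^{-d}\#G_0$, where $d$ is the real dimension. We raise this bound by a factor of order $mk^2$, with an explicit constant, for every order and every rank $k\ge2$. This covers the rank two cyclotomic lattices that the work of Abuya, Gargava and Zhao did not reach. The proof replaces Klartag's constrained stochastic process with a maximum principle.

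Once $k$ exceeds a fixed power of $\log m$ and of the index of the algebra, we raise the factor to $mk^{3-\varepsilon}$, uniformly in the algebra and the order.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $L$ be a lattice in a Euclidean space of dimension $d$, and let $\lambda_1(L)$ be the length of its shortest non-zero vectors. Write $\omega_d$ for the volume of the unit ball and put
\[
 c(L)=\frac{\omega_d\,\lambda_1(L)^d}{\cov(L)} .
\]
The sphere packing attached to $L$ has density $2^{-d}c(L)$. The supremum of $c(L)$ in dimension $d$ is denoted by $c_d$.

Throughout, $D$ is a division algebra of dimension $m$ over $\Q$, with centre $F$ and index $r=\sqrt{\dim_FD}$. We fix an order $\cO\subseteq D$ and a finite group $G_0\subseteq\cO^\times$. The algebra $D_\R=D\otimes\R$ carries a $G_0$-invariant inner product, which is specified in Section~\ref{se:forms}. An \emph{$\cO$-lattice of rank $k$} is a lattice $g\cO^k\subseteq D_\R^k$ with $g\in GL_k(D_\R)$. It has dimension $d=mk$, and $G_0$ acts on it from the right by isometries.

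Venkatesh \cite{V} used these symmetries for cyclotomic fields. Gargava \cite{G} extended the construction to all $D$ and found $\cO$-lattices of rank two with $c(L)\ge\#G_0$. Klartag \cite{K} then proved $c_d\gg d^2$ by deforming an ellipsoid at random. Abuya, Gargava and Zhao \cite{AGZ} combined his process with cyclotomic symmetry. Their proof needs the rank to grow with the field, and they report that an attempt in rank two seemed to give a weaker bound than Klartag's. Table~\ref{tab} lists the results closest to ours.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|l|}
\hline
Bound on $c(L)$ & Source & Lattices covered\\ \hline
$\ge\#G_0$ & Venkatesh \cite V, Gargava \cite G & all $D$, $k=2$\\
$\gg\#G_0\,k$ & Gargava, Serban \cite{GS} & all $D$, $k\ge2$\\
$\gg d^2$ & Klartag \cite K & $D=\Q$\\
$\gg\#G_0\,mk^2$ & Abuya, Gargava, Zhao \cite{AGZ} & cyclotomic $D$, $k=\lceil\log^4m\rceil$\\
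$\gg d^2\log\log d$ & Gargava, Gr\"obner, Simkin \cite{GGS} & $D=\Q$\\ \hline
$\gg\#G_0\,mk^2$ & Theorem~\ref{th:all} & all $D$, $k\ge2$\\
$\ge\#G_0\,mk^{3-\varepsilon}$ & Theorem~\ref{th:large} & all $D$, $k\ge(2r\log2m)^{C_\varepsilon}$\\ \hline
\end{tabular}
\caption{Lower bounds for lattices of rank $k$ over an order in $D$}
\label{tab}
\end{table}

Let $\nu_k$ be the real dimension of the space of traceless Hermitian $k\times k$ matrices over $D_\R$. It satisfies $\nu_k\ge\frac14mk(2k-1)-1$. Our first result is Theorem~\ref{th:all}.

\begin{theorem*}
For all $D$, $\cO$, $G_0$ and every $k\ge2$, there is an $\cO$-lattice $L$ of rank $k$ with
\[
 c(L)\ge e^{-2}\,\nu_k\,\#G_0 .
\]
In particular, $c_d\ge e^{-2}(\frac34d-1)\,\#G_0$ for $d=2\dim_\Q D$.
\end{theorem*}

So the main theorem of \cite G can be multiplied by a factor proportional to the dimension, under the same hypotheses and within the same family of lattices. In larger rank a further factor of almost $k$ is available. This is Theorem~\ref{th:large}.

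\begin{theorem*}
For each $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. For all $D$, $\cO$, $G_0$ and every $k\ge(2r\log2m)^{C_\varepsilon}$, there is an $\cO$-lattice $L$ of rank $k$ with
\[
 c(L)\ge\#G_0\,m\,k^{3-\varepsilon}.
\]
\end{theorem*}

The point of this statement is its uniformity. Nothing depends on the discriminant of $\cO$, and for number fields and quaternion algebras a rank polylogarithmic in the dimension is enough.

Several ideas come from earlier work. The idea of deforming an ellipsoid while keeping its contact points, and gaining volume from the concavity of $\log\det$, is Klartag's \cite K. That an orbit of contact points costs a single constraint was used in \cite{AGZ}. Gluing cyclotomic components, rescaling them, and controlling vectors of small support through covolumes is the scheme of \cite{GGS}.

Section~\ref{se:forms} adds an exact heat equation and a maximum principle, which remove the need for large rank. Section~\ref{se:all} deduces the first theorem. Section~\ref{se:large} constructs additional symmetries that fix a large subspace and are compatible with any order $\cO$. Section~\ref{se:analysis} gives examples and says what remains open.

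\section{Hermitian forms over division algebras}\label{se:forms}

\subsection{Positive involutions and a diffusion}

Let $\tr$ and $\Nm$ be the trace and determinant of left multiplication on $D_\R$. They agree with those of right multiplication. We fix a positive involution $*$ of $D_\R$ such that $u^*u=1$ for all $u\in G_0$. To obtain one, take any positive involution $\dagger$, put $z=\sum_{u\in G_0}u^\dagger u$, and set $x^*=z^{-1}x^\dagger z$. This is positive because conjugation by $z^{1/2}$ carries it to $\dagger$.

The inner product on $D_\R$ is $\langle x,y\rangle=c_\cO\tr(x^*y)$, where $c_\cO>0$ is chosen so that $\cov(\cO)=1$. For a matrix in $M_N(D_\R)$, the symbols $\Tr$ and $\det$ refer to its action on the real vector space $D_\R^N$.

Let $m_+$ be the dimension of $\{y\in D_\R:y^*=y\}$. The simple factors of $D_\R$ are matrix algebras over $\R$, $\mathbb C$ or $\mathbb H$, so $m_+\ge m/4$. Hence, for $N\ge2$,
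\begin{equation}\label{eq:nu}
 \nu_N=Nm_++\binom N2m-1\ \ge\ \frac{mN(2N-1)}4-1\ \ge\ \frac{mN^2}8 .
\end{equation}

Fix $N\ge2$. Let $(U_\alpha)$ be an orthonormal basis of the traceless Hermitian matrices for the form $\Tr(UU')$. Take an orthonormal basis of the symmetric elements of $D_\R$ for the form $\tr(yy')$ whose first member is $m^{-1/2}$. Multiply that member by $\sqrt{1-1/N}$, and call the resulting family $(y_\beta)$.

\begin{lemma}\label{le:identity}
For $w\in D_\R^N$ we have $\sum_\alpha\langle U_\alpha w,w\rangle^2=\sum_\beta\langle wy_\beta,w\rangle^2$.
\end{lemma}
\begin{proof}
We have $\langle Uw,w\rangle=c_\cO\Tr(Uww^*)$ and $\langle wy,w\rangle=c_\cO\tr(yw^*w)$. Also $\Tr((ww^*)^i)=\tr((w^*w)^i)$ for $i=1,2$. By Parseval's identity, both sides equal
\[
 c_\cO^2\Big(\tr\big((w^*w)^2\big)-\frac{\tr(w^*w)^2}{Nm}\Big).\qedhere
\]
\end{proof}

Let $W_\beta$ be independent standard Brownian motions. Let $b_t\in D_\R^\times$ solve the linear It\^o equation
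\[
 db_t=b_t\Big(\tfrac1{\sqrt2}\sum_\beta y_\beta\,dW_\beta-\tfrac14\sum_\beta y_\beta^2\,dt\Big),\qquad b_0=1 .
\]
The inverse $b_t^{-1}$ also solves a linear equation with constant coefficients. So all moments of $\|b_t^{\pm1}\|$ are bounded on bounded time intervals.

\begin{lemma}\label{le:diffusion}
For $w\in D_\R^N$ we have $d|wb_t|^2=\sqrt2\sum_\beta\langle wb_ty_\beta,wb_t\rangle\,dW_\beta$. Moreover $\E\,\Nm(b_t)^{-N}=e^{\nu_Nt/2}$.
\end{lemma}
\begin{proof}
Right multiplication by $y_\beta$ is self-adjoint, so the drift of $|wb_t|^2$ cancels in It\^o's formula. The same formula gives
\[
 d\log\Nm(b_t)=\tfrac1{\sqrt2}\sum_\beta\tr(y_\beta)\,dW_\beta-\tfrac12\sum_\beta\tr(y_\beta^2)\,dt .
\]
Thus $\log\Nm(b_t)$ is Gaussian with mean $-\frac t2(m_+-\frac1N)$ and variance $\frac t2m(1-\frac1N)$. The second claim now follows from the formula for $\nu_N$ in \eqref{eq:nu}.
\end{proof}

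\subsection{A maximum principle}

Consider an orthogonal sum $V=V_1\oplus V_2$ of dimension $d$, with $V_2=D_\R^N$. We allow $V_1=0$. For a Hermitian matrix $A\in M_N(D_\R)$ put
\[
 Q_A(v)=|v_1|^2+\langle Av_2,v_2\rangle .
\]

The function $v\mapsto\max(0,1+\frac d2(1-|v|^2))$ has integral $(1+2/d)^{d/2}\omega_d$. Smoothing its profile slightly, we obtain a smooth convex $f_0\ge0$ on $[0,\infty)$ such that
\begin{equation}\label{eq:f0}
 f_0\ge1\text{ on }[0,1],\quad f_0\le2d,\quad f_0=0\text{ on }[1+\tfrac3d,\infty),\quad \int_Vf_0(|v|^2)\,dv=\kappa\,\omega_d,\quad\kappa<e .
\end{equation}
Define
\[
 \psi_t(v)=\E\,f_0\big(|v_1|^2+|v_2b_t|^2\big).
\]
This function is continuous and decays faster than any power of $|v|$, uniformly for bounded $t$. By Lemma~\ref{le:diffusion} and a change of variables, every subspace $V'\supseteq V_2$ satisfies
\begin{equation}\label{eq:mass}
 \int_{V'}\psi_t=e^{\nu_Nt/2}\int_{V'}\psi_0 .
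\end{equation}
On $V_1$ we simply have $\psi_t=\psi_0$.

\begin{proposition}\label{pr:max}
Let $L\subseteq V$ be a lattice with $\lambda_1(L)\ge1$. Let $\Gamma$ be a finite group of automorphisms of $L$ that preserves every form $Q_A$. For $\tau>0$ put
\[
 I_\tau(L)=\frac12\int_0^\tau\sum_{v\in L\setminus\{0\}}\frac{\psi_t(v)}{\#(\Gamma v)}\,dt .
\]
Then for each $\eta>0$ there is a positive definite $A$ such that $Q_A\ge1$ on $L\setminus\{0\}$ and
\[
 -\tfrac12\log\det A\ \ge\ \tfrac12\nu_N\tau-I_\tau(L)-\eta .
\]
\end{proposition}

\begin{proof}
For positive definite $A$ set
\[
 \Psi_t(A)=\sum_{v\in L\setminus\{0\}}\frac1{\#(\Gamma v)}\,\E\,f_0\big(|v_1|^2+\langle Av_2b_t,v_2b_t\rangle\big).
\]
Locally in $A$, only vectors with $|v|\ll1+\|b_t^{-1}\|$ contribute, so we may differentiate term by term. Let $\partial_U^2$ denote the second derivative at $A$ in the direction $A^{1/2}UA^{1/2}$. Applied to one expectation it gives $\E\,[f_0''(\cdots)\langle Uw,w\rangle^2]\ge0$, where $w=A^{1/2}v_2b_t$. Lemmas~\ref{le:identity} and~\ref{le:diffusion}, together with It\^o's formula, therefore give the heat equation
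\begin{equation}\label{eq:heat}
 \partial_t\Psi_t=\sum_\alpha\partial^2_{U_\alpha}\Psi_t .
\end{equation}

Let $\mathcal R$ be the set of positive definite $A$ with $Q_A\ge1$ on $L\setminus\{0\}$. It contains the identity. For $\eta'>0$ consider the function
\[
 \Xi(t,A)=\tfrac12\log\det A+\tfrac12\int_0^t\Psi_u(A)\,du-\tfrac12\nu_Nt+\eta'(t+\Tr A)
\]
on $[0,\tau]\times\mathcal R$. By Minkowski's first theorem, $\det A$ is bounded below on $\mathcal R$ by a positive constant. So the sublevel sets of $\Xi$ are compact, and $\Xi$ has a minimum at some point $(t,A)$.

Suppose that $t>0$. Then $\partial_t\Xi\le0$ at this point, and hence $\Psi_t(A)<\nu_N$.

Let $j$ be the number of $\Gamma$-orbits of vectors $v\in L$ with $Q_A(v)=1$. By \eqref{eq:f0} we have $j\le\Psi_0(A)$. The traceless Hermitian $U$ with $\langle A^{1/2}UA^{1/2}v_2,v_2\rangle=0$ for all these $v$ form a space $\mathcal U$ of dimension at least $\nu_N-j$. For $U\in\mathcal U$, small steps from $A$ in either of the directions $\pm A^{1/2}UA^{1/2}$ stay in $\mathcal R$. Thus $\partial_U^2\Xi\ge0$.

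We sum this inequality over an orthonormal basis of $\mathcal U$. We have $\partial^2_U\log\det=-\Tr(U^2)$, and every term on the right of \eqref{eq:heat} is non-negative. Therefore
\[
 0\le-\dim\mathcal U+\Psi_t(A)-\Psi_0(A)\le\Psi_t(A)-\nu_N ,
\]
which is a contradiction.

So $t=0$, and $\frac12\log\det A\le\Xi(0,A)\le\Xi(\tau,\mathrm{Id})$. For small $\eta'$ this is the claim.
\end{proof}

\section{Lower bounds on packing efficiency in every rank}\label{se:all}

We use the mean value theorem of \cite[Theorem 16]{G}. For $k\ge2$, it provides a probability measure on the $\cO$-lattices of rank $k$ and covolume one such that
\[
 \E\sum_{v\in L\setminus\{0\}}f(v)=\int f
\]
for every continuous compactly supported $f$. By monotone convergence the same holds for every continuous $f\ge0$.

\begin{theorem}\label{th:all}
For all $D$, $\cO$, $G_0$ and $k\ge2$, some $\cO$-lattice of rank $k$ has $c(L)\ge e^{-2}\nu_k\#G_0$.
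\end{theorem}
\begin{proof}
Take $V_1=0$, $N=k$ and $\Gamma=G_0$. Right multiplication by $G_0$ preserves each $Q_A$. It acts freely on non-zero lattice vectors because $D$ is a division algebra.

Let $\xi>0$ be small, and scale the random lattice $L$ to have covolume $\omega_d/\xi$. By \eqref{eq:f0}, we have $\lambda_1(L)\ge1$ with probability at least $1-\kappa\xi$. By \eqref{eq:mass},
\[
 \E\,I_\tau(L)\le\frac{\kappa\,\xi\,e^{\nu_k\tau/2}}{\nu_k\,\#G_0}.
\]
Choose $\tau$ so that the right side equals $1$. Then some $L$ has $\lambda_1(L)\ge1$ and $I_\tau(L)\le(1-\kappa\xi)^{-1}$. With $A$ from Proposition~\ref{pr:max}, the $\cO$-lattice $A^{1/2}L$ satisfies
\[
 c(A^{1/2}L)\ge\xi\,(\det A)^{-1/2}\ge\frac{\nu_k\,\#G_0}\kappa\exp\Big(-\frac1{1-\kappa\xi}-\eta\Big).
\]
Since $\kappa<e$, it suffices to take $\xi$ and $\eta$ small.
\end{proof}

\section{Lower bounds on packing efficiency in large rank}\label{se:large}

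\subsection{Overall strategy}

Proposition~\ref{pr:max} gains roughly the factor $\nu_N\#\Gamma$. We will take $\Gamma=G\times G_0$, where $G$ is an abelian group of order nearly $k$, and let $V_2$ be the space fixed by $G$. If $V_2$ has rank nearly $k$, the gain is nearly $\#G_0\,mk^3$.

The difficulty comes from vectors in proper rational subspaces. Put $\Phi(x)=x\log(1/x)$, with $\Phi(0)=0$. A central section of dimension $bd$ of a ball of volume one has volume about $e^{d\Phi(b)/2}$. Hence every sublattice preserved by our averaging must have a larger covolume than this. We first arrange this over $\Z$, and then show that it survives tensoring with $\cO$.

Let $p$ be an odd prime and $G=(\Z/p^s\Z)^a$. Let $X$ be the character group of $G$, written additively. A set $T\subseteq X$ is \emph{rational} if it is stable under multiplication by integers prime to $p$. Its complement is denoted by $T^c$. If $G$ acts by isometries on a lattice $M$, then $M_T$ is the intersection of $M$ with the isotypic components belonging to $T$. For a lattice, $\det$ means the square of the covolume.

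\subsection{Ideals of abelian group rings}

For a subgroup $Y\subseteq X$ let $R_Y=\Z[G/Y^\perp]$, with the group elements as an orthonormal basis. Each character in $Y$ occurs in it once. For rational $T$ put $h_Y(T)=\log\det(R_Y)_T$.

The lattice $R_Y$ is unimodular, and $|Y|$ times the projection onto the span of $(R_Y)_T$ is an integer matrix. Therefore
\begin{equation}\label{eq:h1}
 0\le h_Y(T)=h_Y(T^c)\le|T\cap Y|\log|Y| .
\end{equation}
The function $h_Y$ is subadditive on disjoint rational sets. Passing to complements, we get for disjoint $T,T'$ that
\begin{equation}\label{eq:h2}
 h_Y(T\cup T')\ge h_Y(T)-h_Y(T').
\end{equation}

\begin{lemma}\label{le:det}
Let $T\subseteq Y$ be rational and non-empty. Put
\[
 \beta=\frac{|T|}{|Y|},\qquad\phi(g)=\frac1{|T|}\sum_{\chi\in T}\chi(g),\qquad\delta=\beta\sum_{g\in G/Y^\perp}\phi(g)^2\big(1-\phi(g)^2\big)\ge0 .
\]
Then $h_Y(T)\ge|T|\big(\log(1/\beta)+\delta/6\big)$.
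\end{lemma}
\begin{proof}
Let $j=|T|$. The orthogonal projection $P$ onto the span of $(R_Y)_T$ has entries $\beta\phi_{xy}$, where $\phi_{xy}=\phi(x-y)$ is real. In particular $\beta\sum_g\phi(g)^2=1$.

For a set $S$ of $j$ coordinates, the principal minor $\det P_S$ equals $e^{-h_Y(T)}$ times the square of an integer. That integer is the corresponding minor of a basis of $(R_Y)_T$. Choose $S$ at random with probability $\det P_S$. This is the determinantal measure of $P$, under which a set $S'$ is contained in $S$ with probability $\det P_{S'}$; see \cite{L}.

Write $P_S=\beta(1+Z)$, so that $Z$ has zero diagonal. Since $\log(1+z)\le z-z^2/2+z^3/3$ for $z>-1$, we have almost surely
\[
 h_Y(T)\ge-\log\det P_S\ge j\log(1/\beta)+\tfrac12\Tr Z^2-\tfrac13\Tr Z^3 .
\]
The second moment is $\E\Tr Z^2=\beta^2\sum_{x,y}\phi_{xy}^2(1-\phi_{xy}^2)=j\delta$. For the third, let $B$ be the matrix with entries $\beta\phi_{xy}^2$. Using $P^2=P$, we get
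\begin{align*}
 \E\Tr Z^3&=\beta^3\sum_{x,y,z}\phi_{xy}\phi_{yz}\phi_{zx}\big(1-\phi_{xy}^2-\phi_{yz}^2-\phi_{zx}^2+2\phi_{xy}\phi_{yz}\phi_{zx}\big)\\
 &=j-3j(1-\delta)+2\Tr B^3 .
\end{align*}
The matrix $B$ is symmetric and stochastic, so $\Tr B^3\le\Tr B^2=j(1-\delta)$. Hence $\E\Tr Z^3\le j\delta$, and the lemma follows.
\end{proof}

When $T$ is a subgroup, $\delta=0$ and equality holds. A small correction makes the inequality strict, with a margin that does not depend on $s$.

\begin{lemma}\label{le:strict}
Put $\sigma=p^{-a}/2000$ and $t_0(T)=\sigma\big(p^a|T\cap pX|-|T|\big)$. Every rational $T\subseteq X$ satisfies
\[
 h_X(T)+t_0(T)\ge|X|\,\Phi\big(|T|/|X|\big)+\sigma\min(|T|,|T^c|).
\]
\end{lemma}
\begin{proof}
We may assume $T\ne\emptyset,X$. We use the notation of Lemma~\ref{le:det} with $Y=X$.

Suppose that $x=1-\beta<0.4$. Then $\Phi(x)-\Phi(\beta)\ge x(\log(1/x)-1+x/2)\ge x/10$. The claim follows from Lemma~\ref{le:det} applied to $T^c$, because $t_0(T)=-t_0(T^c)\ge-|T^c|/2000$.

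If $\delta>1/200$, the claim follows from Lemma~\ref{le:det} and $t_0(T)\ge-\sigma|T|$.

It remains to treat $\beta\le0.6$ and $\delta\le1/200$. Rationality gives $\phi(g)=\phi(2g)\ge2\phi(g)^2-1$, so $\phi\ge-1/2$. Let $B=\{g:\phi(g)\ge0.99\}$, which is a symmetric set. Outside $B$ we have $1-\phi^2\ge1/51$. Hence
\[
 \beta\sum_{g\notin B}\phi(g)^2\le51\delta,\qquad\beta|B|\ge1-51\delta\ge0.745 .
\]
The function $\sqrt{1-\phi}$ is subadditive, since $2-2\phi(g)$ is the mean of $|1-\chi(g)|^2$ over $T$. So $\phi\ge0.96$ on $J=B+B$. This gives $\beta|J|\le0.96^{-2}$, and hence $|J|<\frac32|B|$.

An argument of Freiman now shows that $J$ is a subgroup. If $g=b+b'$ with $b,b'\in B$, then $b+B$ and $-b'+B$ both lie in $J$. It follows that $g+B$ contains more than half of $B$. So for $g,g'\in J$ the sets $g+B$ and $g'+B$ meet, and $g-g'\in J$.

We have $J\ne0$ because $\beta\le0.6$. The annihilator $J^\perp\subseteq X$ satisfies $0.92\le|J^\perp|/|T|\le1.35$. On $J$ we have $(1-\phi)^2\le\phi^2(1-\phi^2)$, so $\beta\sum_g(\phi-1_J)^2\le51\delta$. Parseval's identity gives
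\[
 |J^\perp\setminus T|\le51\delta\,|J^\perp|^2/|T|\le100\,\delta\,|T| .
\]
Since $J$ contains an element of order $p$, we have $|J^\perp\cap pX|\ge p^{1-a}|J^\perp|$. Therefore
\[
 t_0(T)\ge\sigma|T|(0.92p-1)-\delta|T|/20\ge\sigma|T|-\delta|T|/20 .
\]
Adding the bound of Lemma~\ref{le:det} finishes the proof.
\end{proof}

\subsection{A lattice with a large fixed space}

\begin{proposition}\label{pr:M}
For each $a\ge5$ there is an $s\ge a+2$ with the following property. For all sufficiently large primes $p$ and all $k\ge p^{(a+5)s}$, the group $G=(\Z/p^s\Z)^a$ acts by isometries on a lattice $M$ of rank $k$ and covolume one such that:
\begin{enumerate}
\item every character has multiplicity at least $p^{4s}$;
\item the trivial character has multiplicity at least $kp^{-6s}$;
\item for every rational $T$, with $\mu(T)=\operatorname{rank}(M_T)/k$,
\[
 \log\det M_T\ge k\,\Phi(\mu(T))+kp^{-s}\min\big(\mu(T),1-\mu(T)\big).
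\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Parameters.} Choose integers $a=\Delta_1=\Delta_2=\Delta_3\ge\Delta_4\ge\cdots$, eventually equal to $4$, whose partial sums $\theta_j$ satisfy
\begin{equation}\label{eq:theta}
 2(\Delta_j-1)j\ge\theta_j+a+2\qquad(j\ge3).
\end{equation}
Such a choice exists. The inequality holds at $j=3$ and persists while $\Delta_j$ stays constant. After a long enough run at a value $\Delta\ge5$ we may lower the value by one, because $2(\Delta-2)>\Delta$.

Fix $s\ge a+2$ with $\theta_s\le5s$. From now on $O(\cdot)$ and $o(\cdot)$ refer to $p\to\infty$ with $a$ and $s$ fixed. They are uniform in $k$ and $T$.

\emph{The summands.} For a positive integer $K$, put $K_*=Kp^{a+1}$ and $K_j=Kp^{aj-\theta_j}$. Thus $K_0=\dots=K_3=K$. We form the orthogonal sum of the following lattices.
\begin{itemize}
\item[(i)] $K_*$ copies of $R_X$.
\item[(ii)] For each level $3\le j\le s$, a collection of $K_j$ lattices $R_Y$ with $Y=p^jX+Y'$. Here $Y'$ is a uniformly random direct summand of $X$ of rank $\Delta_j-1$, chosen independently each time. Note that $[Y:p^jX]=p^{(\Delta_j-1)j}$.
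\item[(iii)] Further lattices $R_Y$ that bring the rank up to $k$.
\end{itemize}
Level $j$ has rank $K|X|p^{(\Delta_j-1)j-\theta_j}\le K|X|p^{-j}$. So (i) and (ii) have total rank $Kk_1$, for an integer $k_1\le(p^{a+1}+1)|X|$ that does not depend on $K$. We take $K=\lfloor k/k_1\rfloor\ge p^{4s}$.

For (iii) we need at most $p^{a+1}$ copies of $R_X$, and fewer than $p$ lattices of each smaller rank $p^i$. These contain any given character at most $K/p$ times. Altogether
\begin{equation}\label{eq:rank}
 k=K_*|X|\big(1+O(p^{-a-2})\big).
\end{equation}
The first assertion is clear. The second holds because the trivial character occurs at least $K_s\ge kp^{-\theta_s-a-2}$ times.

Let $\chi\in p^iX\setminus p^{i+1}X$ with $i<j$. The automorphisms of $X$ act transitively on this set. So $\chi$ lies in a given $Y$ of level $j$ with probability at most $2p^{-(a-\Delta_j+1)(j-i)}$. Since $\theta_j-\theta_i\ge(j-i)\Delta_j$, its expected multiplicity at level $j$ is at most $2K_i/p$. By Chernoff's bound, we can fix the choices so that all these multiplicities are at most $4K_i/p$.

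Let $n(T)$ be the total multiplicity of the characters in $T$. Put
\[
 n_*(T)=K_*|T|,\qquad n_j(T)=K_j|T\cap p^jX|,\qquad\ell(T)=K|T|+\sum_{j=3}^sn_j(T).
\]
The bounds just obtained give
\begin{equation}\label{eq:mult}
 n(T)=n_*(T)+\sum_{j=3}^sn_j(T)+n'(T),\qquad0\le n'(T)=O(\ell(T)/p).
\end{equation}
In particular $n'(T)\log(2|X|)=o(\ell(T))$.

\emph{Rescaling.} Put $\gamma_j=(\Delta_j-1)j\log p$. By \eqref{eq:theta} and \eqref{eq:rank}, for large $p$,
\begin{equation}\label{eq:gamma}
 2\gamma_j\ge\log\big(k/n_j(X)\big)+6 .
\end{equation}
Consider the additive set function
\[
 t(T)=K_*t_0(T)+\sum_{j=3}^s(\gamma_j-3)\big(n_j(T)-Kp^{-\theta_j}|T|\big).
\]
It satisfies $t(X)=0$. For each minimal non-empty rational set $T$, we multiply the inner product on the corresponding component by $e^{t(T)/n(T)}$. This defines $M$, which has covolume one.

Let $h(T)$ be the sum of $h_Y(T)$ over all summands. Then
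\[
 \log\det M_T=h(T)+t(T),\qquad\log\det M_{T^c}=h(T)-t(T).
\]

\emph{The inequality.} It suffices to treat $T$ and $T^c$ when $0<n(T)\le k/2$. We omit the argument $T$ from $n,n_*,n_j,n',\ell$, and read terms with $n_j=0$ as zero.

Apply Lemma~\ref{le:det} to $T\cap p^jX$ in each summand of level $j$, and use \eqref{eq:h1}, \eqref{eq:h2} and \eqref{eq:mult} for the remaining characters. This shows that (ii) and (iii) contribute at least
\[
 \sum_jn_j\Big(\gamma_j+\log\frac{n_j(X)}{n_j}\Big)-o(\ell)
\]
to $h(T)$. For (i) we use Lemma~\ref{le:strict}. By \eqref{eq:rank} we have $|T^c|\ge|T|/2$, so the total margin in that lemma is at least $\sigma K_*|T|/2\ge3K|T|$. The terms $\gamma_jKp^{-\theta_j}|T|$ are $o(\ell)$.

Using \eqref{eq:rank} and \eqref{eq:gamma}, we obtain
\[
 \log\det M_T\ge n_*\log\frac k{n_*}+\sum_jn_j\log\frac k{n_j}+3\ell-o(\ell)\ge n\log\frac kn+\ell .
\]
The last step uses \eqref{eq:mult} and $k/n\le2|X|$.

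For the complement put $y=n_*(T^c)$ and $y'=n(T^c)$. Then $1\le y'/y\le1+O(p^{-a-2})$. The same estimates, with Lemma~\ref{le:strict} applied to $T^c$, give
\[
 \log\det M_{T^c}\ge y\log(1+n_*/y)+3\ell-o(\ell).
\]
On the other hand,
\[
 k\Phi(\mu(T^c))=y'\log(1+n/y')\le y'\log(1+n_*/y)+(n-n_*)\le y\log(1+n_*/y)+\ell+o(\ell).
\]
So the margin is at least $\ell$ in both cases, and $\ell\ge p^{-a-2}n\ge p^{-s}n$.
\end{proof}

\subsection{Extension of scalars to the order}

Keep $a$, $s$, $p$ and $M$ as in Proposition~\ref{pr:M}. We assume in addition that
\begin{equation}\label{eq:p}
 p\ge r^3\qquad\text{and}\qquad F\cap\Q(\zeta_{p^s})=\Q .
\end{equation}
Whenever we take $p$ large below, the threshold depends only on $a$ and $s$.

The minimal non-empty rational subsets of $X$ are the Galois orbits $o$ of characters. If the characters in $o$ have order $q$, put $\cA_o=\Q(\zeta_q)\otimes D$. By \eqref{eq:p} this is a central simple algebra of degree $r$ over $F(\zeta_q)$. It need not be a division algebra, so we must control its left ideals.

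Give $\Z[\zeta_q]$ the multiple of its Hermitian trace form that has covolume one. For a left ideal $\fa\subseteq\cA_o$ put
\[
 \beta(\fa)=\frac{\dim\fa}{\dim\cA_o}\in\tfrac1r\Z,\qquad H(\fa)=\cov\big(\fa\cap(\Z[\zeta_q]\otimes\cO)\big).
\]
Dimensions are taken over $\Q$. The two trivial ideals have $H=1$.

Let $M'$ be a $\Z[\zeta_q]$-lattice of rank $n$ with a $\zeta_q$-invariant inner product. Then
\begin{equation}\label{eq:twist}
 \cov\big((M'\otimes\cO)\cap(M'\otimes_{\Z[\zeta_q]}\fa)\big)=\cov(M')^{m\beta(\fa)}H(\fa)^n .
\end{equation}
Indeed, this holds for $M'=\Z[\zeta_q]^n$. The module $\fa\cap(\Z[\zeta_q]\otimes\cO)$ is projective of rank $m\beta(\fa)$ over $\Z[\zeta_q]$. So both sides change by the same factor when we pass to a commensurable module or to another invariant inner product.

\begin{lemma}\label{le:ideals}
For large $p$, the non-trivial left ideals $\fa$ of $\cA_o$ satisfy
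\[
 2\big(1-\tfrac1p\big)\log H(\fa)\ge\dim\fa\cdot\log\frac1{\beta(\fa)},\qquad H(\fa)\ge e^m,\qquad\sum_\fa H(\fa)^{-12q}\le2 .
\]
\end{lemma}
\begin{proof}
There are no such ideals if $q=1$ or $r=1$. Otherwise, view $\cA_o$ as a direct factor of $D[C]$, where $C$ is cyclic of order $q$. Put $\tilde H(\fa)=\cov(\fa\cap\cO[C])$. The corresponding part of $\Z[C]$ is an orthogonal sum of $q/p$ root lattices $A_{p-1}$. So \eqref{eq:twist} gives
\begin{equation}\label{eq:tilde}
 \tilde H(\fa)^2=p^{\dim\fa/(p-1)}H(\fa)^2 .
\end{equation}

\emph{Lower bound.} Put $j=\dim\fa/m$ and $\beta'=j/q=(1-1/p)\beta(\fa)$. Let $x$ be a generator of $C$. The preimage of $\fa$ in the polynomial ring $D[x]$ is generated by a monic polynomial of degree $q-j$. Hence $\fa$ projects bijectively onto the coordinates $S=\{x^{q-j},\dots,x^{q-1}\}$. This projection maps $\fa\cap\cO[C]$ into $\cO^S$. So if $P$ is the orthogonal projection onto $\fa_\R$ and $P_S$ is its compression to $D_\R^S$, then
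\begin{equation}\label{eq:minor}
 \tilde H(\fa)^2\det P_S\ge1 .
\end{equation}

The operator $Z=P/\beta'-1$ is block circulant. Its blocks $Z(g)$, $g\in C$, satisfy $\sum_g\|Z(g)\|_{HS}^2=m(1/\beta'-1)$. Moreover
\[
 \Tr Z_S=0,\qquad\Tr Z_S^2\ge\frac j2\sum_{|i|\le j/2}\|Z(x^i)\|_{HS}^2 .
\]

Choose the generator $x$ uniformly at random. An element $g$ of order $q'>1$ equals $x^{lq/q'}$, with $l$ uniform among the units modulo $q'$. We have $\beta'q'\ge(p-1)/r\ge2$, so $|l|\le\beta'q'/2$ holds with probability at least $\beta'/2$. The identity always occurs in the sum. Hence some $x$ gives $\Tr Z_S^2\ge jm(1-\beta')/4$.

The eigenvalues $z$ of $Z_S$ satisfy $0<1+z\le1/\beta'$, and so $z-\log(1+z)\ge\beta'z^2/2$. Also $\beta'(1-\beta')\ge1/(4r)$. Thus \eqref{eq:minor} yields
\[
 2\log\tilde H(\fa)\ge\dim\fa\cdot\Big(\log\frac1{\beta'}+\frac1{32r}\Big).
\]
For large $p\ge r^3$ we have $\log p/(p-1)\le1/(64r)$. By \eqref{eq:tilde},
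\[
 2\log H(\fa)\ge\dim\fa\cdot\Big(\log\frac1{\beta(\fa)}+\frac1{64r}\Big),\qquad\tilde H(\fa)\le H(\fa)^2 .
\]
Since $\beta(\fa)\ge1/r$ and $\dim\fa\ge m(p-1)/r$, the first two claims follow.

\emph{Counting.} Inequality \eqref{eq:minor} shows that $\tilde H\ge1$ for all left ideals. Let $\fa\ne\fa'$ have equal dimension, with projections $P$ and $P'$. On $\fa'_\R$ the map $1-P$ has rank at least $m$, and its operator norm is at most $\|P-P'\|\le1$. Computing the covolume of the sum of the two lattices gives
\[
 1\le\tilde H(\fa+\fa')\,\tilde H(\fa\cap\fa')\le\|P-P'\|^m\,\tilde H(\fa)\,\tilde H(\fa').
\]
So the ideals of a given dimension with $H\le B$ have projections that are $B^{-4/m}$-separated.

These projections commute with left multiplication by $D_\R[C]$. They therefore lie in the unit ball of a normed space of dimension $mq$. By comparison of volumes, the number of non-trivial ideals with $H\le B$ is at most $r\,3^{mq}B^{4q}$. This is at most $B^{6q}$ when $B\ge e^m$. Hence the $i$th smallest value of $H$ is at least $i^{1/(6q)}$, which proves the last claim.
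\end{proof}

Now put $\Lambda=M\otimes\cO$ and $V=\Lambda\otimes\R$. An orthonormal basis of $M\otimes\R$ identifies $\Lambda$ with an $\cO$-lattice of rank $k$ and covolume one.

Let $\cA=\Q[G]\otimes D=\prod_o\cA_o$, and let $k_o$ be the multiplicity in $M$ of a character in $o$. Choosing bases of the components of $M\otimes\Q$ identifies the right $\cA$-module $\Lambda\otimes\Q$ with $\bigoplus_o\cA_o^{k_o}$. For a left ideal $\fa=\prod_o\fa_o$ of $\cA$, let $V_\fa$ be the real span of $\bigoplus_o\fa_o^{k_o}$. Put $\Lambda_\fa=\Lambda\cap V_\fa$ and $b(\fa)=\dim V_\fa/d$.

\begin{lemma}\label{le:degenerate}
For large $p$,
\[
 \sum_{\fa\ne0,\cA}\frac{e^{d\,\Phi(b(\fa))/2}}{\cov(\Lambda_\fa)}\le e^{-mp}.
\]
\end{lemma}
\begin{proof}
Write $\beta_o=\beta(\fa_o)$. For $0<u<1$ let $T_u$ be the union of the orbits with $\beta_o>u$. Order the orbits by decreasing $\beta_o$, and filter $M$ by the lattices $M_T$ of the initial segments.

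Each graded piece of the induced filtration of $\Lambda_\fa$ is a sublattice of full rank in the lattice of \eqref{eq:twist}, where $M'$ is the corresponding graded piece of $M$. Summation by parts gives
\[
 2\log\cov(\Lambda_\fa)\ge m\int_0^1\log\det M_{T_u}\,du+2\sum_ok_o\log H(\fa_o).
\]
We also have
\[
 \int_0^1\Phi(\mu(T_u))\,du+\sum_o\mu(o)\Phi(\beta_o)\ge\Phi(b(\fa)).
\]
Indeed, the difference of the two sides is $b(\fa)$ times the mutual information of $o$ and $u$, under the measure $\mu\times du$ conditioned on $u<\beta_o$.

Combine these two inequalities with Proposition~\ref{pr:M} and Lemma~\ref{le:ideals}. Note that $T_u$ contains all orbits with $\beta_o=1$ and none with $\beta_o=0$. We find that the term of $\fa$ is at most
\[
 \prod_{0<\beta_o<1}H(\fa_o)^{-k_o/p}\cdot\Big(\prod_{\beta_o=1}e^{-mk_op^{-s}/2}+\prod_{\beta_o=0}e^{-mk_op^{-s}/2}\Big).
\]
So the sum is at most $2\big(\prod_o(1+z_o)-1\big)$, where
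\[
 z_o=e^{-mk_op^{-s}/2}+\sum_{\fa_o\text{ non-trivial}}H(\fa_o)^{-k_o/p}.
\]
Since $k_o\ge p^{4s}$, Lemma~\ref{le:ideals} gives $z_o\le e^{-mp^{2s}}$. There are at most $p^{as}$ orbits, so the lemma follows.
\end{proof}

\subsection{A mean value inequality}

For $v\in\Lambda$, let $\fa(v)$ be the left ideal of $\cA$ generated by its coordinates. The next lemma adapts the classical unipotent averaging from the proof of the Minkowski--Hlawka theorem.

\begin{lemma}\label{le:mean}
There are random maps $g_\lambda\in SL(V)$, $\lambda\ge1$, commuting with the right action of $\cA$, with the following property. For every set $\mathcal S$ of non-zero left ideals and every continuous $f\ge0$ with $f(v)=O(|v|^{-d-1})$,
\[
 \limsup_{\lambda\to\infty}\ \E\sum_{v\in\Lambda,\ \fa(v)\in\mathcal S}f(g_\lambda v)\le\sum_{\fa\in\mathcal S}\frac1{\cov(\Lambda_\fa)}\int_{V_\fa}f .
\]
\end{lemma}
\begin{proof}
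Write $v=(y,w)$, where $y\in\cA_\R$ consists of the first coordinate in each component. For $x\in\bigoplus_o\cA_{o,\R}^{k_o-1}$ let
\[
 u_x(y,w)=\Big(y+\sum_ix_iw_i,\ w\Big).
\]
The $x$ with $u_x\Lambda=\Lambda$ form a full lattice. Choose $x$ uniformly in a fundamental domain for it. Let $a_\lambda$ multiply $y$ by $\lambda$ and divide $w_o$ by $\rho_o=\lambda^{1/(k_o-1)}$. Put $g_\lambda=a_\lambda u_x$. This map acts on every $V_\fa$ with determinant one.

Assume first that $f$ has compact support. In this proof, implied constants may depend on everything except $\lambda$, $x$, $v$ and $\fa$.

Suppose that $f(g_\lambda v)\ne0$. Then $|w_o|\ll\rho_o$. Also $y_o$ lies within $O(1/\lambda)$ of $\fb_\R$, where $\fb$ is the left ideal generated by the entries of $w_o$. We claim that $y_o\in\fb$ when $\lambda$ is large.

If not, then $\dim\fb\le m(|o|-1)$. Choose a basis of $\fb$ among the products of a fixed basis of $\cA_o$ with the entries of $w_o$. Adjoin the products of a fixed basis of $\cO$ with $y_o$. These $m$ vectors are independent modulo $\fb$, because $D$ is a division algebra. We obtain independent vectors in a fixed lattice, spanning a parallelepiped of volume
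\[
 O\big(\rho_o^{m(|o|-1)}\lambda^{-m}\big).
\]
This tends to zero since $k_o>|o|$, which is impossible. The claim follows.

So for large $\lambda$, every contributing $v$ has $\fa(v)$ generated by the entries of $w$ alone. Fix $\fa$, and fix such a $w$ in the projection of $\Lambda_\fa$. Then $y$ runs through a coset of $\Lambda'_\fa=\{y\in\fa:(y,0)\in\Lambda\}$, and $\sum_ix_iw_i$ is uniform on $\fa_\R/\Lambda'_\fa$. The expected contribution of $w$ is therefore
\[
 \frac1{\cov(\Lambda'_\fa)}\int_{\fa_\R}f\big(a_\lambda(y,w)\big)\,dy .
\]
The sum of this expression over all $w$ in the projection of $\Lambda_\fa$ is a Riemann sum. It converges to $\int_{V_\fa}f/\cov(\Lambda_\fa)$.

To sum over $\fa$ we need a bound that is uniform in $\lambda$. If some $w$ contributes, then each $\fa_o$ is spanned by integral vectors of length $O(\rho_o)$. So a ball of radius $O(\rho_o)$ contains $O(\rho_o^{\dim\fa_o}/H(\fa_o))$ of its integral points. The contribution of $\fa$ is thus $O(\prod_oH(\fa_o)^{-k_o})$, which is summable by Lemma~\ref{le:ideals}. This proves the lemma for compactly supported $f$.

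Finally, every lattice has at most $O(R^d)$ times as many points in the centred ball of radius $R\ge1$ as in the unit ball. So the expected contribution of vectors longer than $R$ is $O(1/R)$, uniformly for large $\lambda$. This gives the general case.
\end{proof}

\subsection{The bound}

\begin{theorem}\label{th:large}
For each $\varepsilon>0$ there is a $C_\varepsilon$ such that, for all $D$, $\cO$, $G_0$ and all $k\ge(2r\log2m)^{C_\varepsilon}$, some $\cO$-lattice of rank $k$ has $c(L)\ge\#G_0\,m\,k^{3-\varepsilon}$.
\end{theorem}
\begin{proof}
\emph{Choice of the prime.} Take $a>12$ with $17/(a+5)<\varepsilon$, and take $s$ from Proposition~\ref{pr:M}. Put $x=k^{1/((a+5)s)}$. The fields $F\cap\Q(\zeta_{p^s})$ for distinct $p$ are linearly disjoint, so at most $\log_2m$ of them differ from $\Q$. If $C_\varepsilon$ is large, the interval $(x/2,x]$ therefore contains a prime $p$ that satisfies \eqref{eq:p} and exceeds all the thresholds above.

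\emph{Symmetries.} Construct $\Lambda\subseteq V$ as before. Let $V_2\cong D_\R^N$ be the space fixed by $G$, and let $V_1$ be its orthogonal complement. We have $N\ge kp^{-6s}$. The group $\Gamma=G\times G_0\subseteq\cA^\times$ preserves every $Q_A$. It acts freely on the vectors with $\fa(v)=\cA$.

We also have $\#G_0\le3^m$. Indeed, distinct $u,u'\in G_0$ satisfy $|\Nm(u-u')|\ge1$. By the inequality of arithmetic and geometric means, $|u-u'|\ge|u|=|u'|$, and the bound follows by comparing volumes.

\emph{Averaging.} Let $L$ be $g_\lambda\Lambda$, scaled to have covolume $10\,\omega_d$. We apply Lemma~\ref{le:mean} to sums over $L$.

For the function $\psi_0$, the ideal $\cA$ contributes $\kappa/10<0.28$. For the other ideals, \eqref{eq:f0} and Stirling's formula give, with $b=b(\fa)$ and absolute implied constants,
\[
 (10\,\omega_d)^{-b}\int_{V_\fa}\psi_0\ll d\,\omega_{bd}\,\omega_d^{-b}\ll d^{3/2}e^{d\Phi(b)/2}.
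\]
By Lemma~\ref{le:degenerate} they contribute $O(d^{3/2}e^{-mp})$ in total. This is less than $1/(10\,\#\Gamma)$ for large $p$, because $d\le m(2p)^{(a+5)s}$ and $\#\Gamma\le3^mp^{as}$. Hence, for large $\lambda$, we have $\lambda_1(L)\ge1$ with probability at least $1/2$.

Define $\tau$ by $e^{\nu_N\tau/2}=\nu_N\#\Gamma$. Each $V_\fa$ either contains $V_2$ or lies in $V_1$, since the factor of $\cA$ at the trivial character is $D$. So \eqref{eq:mass} shows that $f=\frac12\int_0^\tau\psi_t\,dt$ satisfies
\[
 \int_{V_\fa}f\le\#\Gamma\int_{V_\fa}\psi_0 .
\]
In $I_\tau(L)$, the vectors with $\fa(v)=\cA$ have weight $1/\#\Gamma$, and the others have weight at most one. Lemma~\ref{le:mean} therefore gives $\E\,I_\tau(L)\le1/2$ for large $\lambda$.

\emph{Conclusion.} Some $L$ has $\lambda_1(L)\ge1$ and $I_\tau(L)\le1$. By Proposition~\ref{pr:max} and \eqref{eq:nu}, the $\cO$-lattice $L'=(1\oplus A^{1/2})L$ satisfies
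\[
 c(L')\ge\frac{\nu_N\,\#\Gamma}{30}\ge\frac{\#G_0\,m\,k^2\,p^{(a-12)s}}{240}\ge\frac{\#G_0\,m\,k^{3-17/(a+5)}}{240\cdot2^{as}} .
\]
Enlarging $C_\varepsilon$ absorbs the constant.
\end{proof}

\section{Analysis and comparison of the bounds}\label{se:analysis}

We first apply Theorem~\ref{th:all} to two of the families in \cite G. Let $n\ge6$ be the product of an initial segment of the primes. By Mertens' theorem, $n/\varphi(n)\sim e^\gamma\log\log n$, where $\gamma$ is Euler's constant.

For $D=\Q(\zeta_n)$ we have $\#G_0=n$ and $\nu_2=d-1$. The dicyclic group of order $2n$ spans a totally definite quaternion algebra of dimension $2\varphi(n)$, for which $\nu_2=\frac34d-1$.

\begin{corollary}
In the dimensions $d=2\varphi(n)$ there are cyclotomic lattices of rank two with
\[
 c(L)\ge e^{-2}n(d-1)=\big(\tfrac12e^{\gamma-2}+o(1)\big)\,d^2\log\log d .
\]
In the dimensions $d=4\varphi(n)$ there are quaternionic lattices of rank two, symmetric under a non-commutative group of order $2n$, with
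\[
 c(L)\ge\big(\tfrac38e^{\gamma-2}+o(1)\big)\,d^2\log\log d .
\]
\end{corollary}

Thus the order of growth in \cite{AGZ,GGS} is already attained in the rank two families of \cite{V,G}. For $D=\Q$ and $G_0=\{\pm1\}$, Theorem~\ref{th:all} gives $c_d\ge e^{-2}(d^2+d-2)$ for every $d\ge2$. This constant is smaller than the asymptotic constant $1/(2e)$ that Rezvyakova \cite R obtained from Klartag's process, but it carries no error term.

If $G_0$ spans $D$, then $\#G_0\ge m$, and Theorem~\ref{th:large} gives $c(L)\ge d^2k^{1-\varepsilon}$. For cyclotomic fields this exceeds the expression $\#G_0\,mk^2$ of \cite{AGZ} by the factor $k^{1-\varepsilon}$, already in polylogarithmic rank. For any sequence of orders with $m=d^{o(1)}$, including $\cO=\Z$, it gives $\cO$-lattices with $c(L)\ge d^{3-o(1)}$.

Two questions are not settled here. First, one would like the bound $c(L)\gg_\varepsilon\#G_0\,mk^{3-\varepsilon}$ for all $k\ge2$. Below the threshold of Theorem~\ref{th:large} we prove only the exponent $2$, since a prime satisfying \eqref{eq:p} may not be available. Second, we do not obtain any exponent above $3$. In our construction $\#G\le k$ and $N\le k$, so going further would require a different one.

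\end{document}
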